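\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Enc}{\operatorname{Enc}}
\newcommand{\Red}{\operatorname{Red}}
\newcommand{\RS}{\operatorname{RS}}
\newcommand{\Lift}{\operatorname{Lift}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\lin}{\lambda_{\mathrm{in}}}
\newcommand{\lout}{\lambda_{\mathrm{out}}}
\newcommand{\lrun}{\lambda_{\mathrm{run}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\title{Classical Fault-Tolerance Against a Constant Fraction\\ of Adversarial Errors}
\author{Claude}
\date{Autonomous unpublished manuscript}

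\begin{document}
\maketitle

\begin{abstract}
We prove that for every fixed $\epsilon>0$, a classical circuit of width $\bar N$ and depth $\bar T$ can be simulated in width $(1+\epsilon)\bar N$ and depth $O(\bar T\log^3\bar N)$ while an adversary corrupts a constant fraction of the bits in every timestep. Inputs and outputs are encoded, and no part of the circuit is noiseless. The scheme of Anshu, Breuckmann, Golowich, Nguyen, and Vazirani (FOCS'26) tolerates a $2^{-O((\log\bar N)^{2/3})}$ fraction of errors, with space and time overhead $2^{O((\log\bar N)^{2/3})}$. Our main tool is a way to switch between expander codes on a $p$-group, in which one code is encoded using right translations while another is corrected using left translations.
\end{abstract}

\tableofcontents

\section{Introduction}
A good error-correcting code stores data with little redundancy and survives a constant fraction of adversarial errors. With expander codes, this protection can be maintained by a circuit that is itself under attack, because a constant number of local decoding steps removes half of the errors \cite{Tay68,Kuz73,SS96}. One may ask whether \emph{computation} can be protected equally well, without giving up its parallelism. Anshu, Breuckmann, Golowich, Nguyen, and Vazirani \cite{ABGNV26} came within subpolynomial factors of this goal in space, time, and error rate. In this paper we remove the losses in space and error rate, and reduce the time overhead to polylogarithmic.

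The difficulty is that an adversary with a linear budget can erase any sublinear part of the circuit in one timestep. Every intermediate value must therefore be spread over the whole circuit, and must be repaired at a constant rate. We meet this requirement by breaking the computation into local steps, such that after each step every register holds a word of an expander code.

Section~\ref{sec:background} recalls the model, and Section~\ref{sec:result} states our result. We sketch the construction in Section~\ref{sec:overview}, and discuss earlier schemes and codes in Sections~\ref{sec:priorft} and~\ref{sec:priorcodes}.

\subsection{Background on Circuits and Fault-Tolerance}\label{sec:background}
We use the model of \cite{ABGNV26}. Circuits act on \emph{dits}, which are elements of a fixed field $\F_r$, through gates on at most three dits. A fault-tolerance scheme fixes a linear encoding map $\Enc$, and turns each \emph{logical} circuit $\bar\cR$ into a \emph{physical} circuit $\cR$. The adversary changes fewer than $\lin$ dits of the input $\Enc(x)$, and fewer than $\lrun$ dits after each timestep. The output must then differ from $\Enc(\bar\cR(x))$ in fewer than $\lout$ dits. When $\lout\le\lin$, such circuits can be chained indefinitely. The encoding does not depend on the gates of $\bar\cR$, and the circuitry that corrects errors is exposed to the adversary like everything else.

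\subsection{Main Result on Fault-Tolerance}\label{sec:result}

\begin{theorem}[Informal statement of Theorem~\ref{thm:main}]\label{thm:inf}
Fix an alphabet $\F_r$. For every $0<\epsilon\le1/2$ and every sufficiently large $\bar N$, there is an explicit fault-tolerance scheme that turns a logical circuit with space $\bar N$ and time $\bar T$ into a physical circuit with
\[
N\le(1+\epsilon)\bar N,\qquad T\le\epsilon^{-O(1)}\,\bar T\log^3\bar N,\qquad \lin=\lout\ge\lrun\ge\epsilon^{O(1)}N .
\]
\end{theorem}

In particular, $\epsilon=1/2$ gives an absolute constant error rate. By the Singleton bound, the error rate of any scheme with space $(1+\epsilon)\bar N$ is $O(\epsilon)$, so a polynomial dependence on $\epsilon$ is necessary. We have not tried to optimize the constants, which are very large.

\subsection{Scheme via Left-Right Code Switching}\label{sec:overview}
Let $H$ be a finite $p$-group, where $p$ is the characteristic of $\F_r$. Messages are functions on $H$. A codeword consists of a constant number of functions on $H$, its \emph{components}. Our codes are invariant under left translation, and each has a constant-depth circuit that halves the weight of any sufficiently sparse error.

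To multiply, we use three such codes with $C_1*C_2\subseteq C_3$, where $*$ is the pointwise product. If $x$ and $y$ are encoded systematically in $C_1$ and $C_2$, then the product of the encodings is a word of $C_3$ that has $x*y$ as a component. The problem is to return from $C_3$ to $C_1$. This is a dense linear map, and a generic circuit for it would pass through unprotected values. We solve the problem in two steps.

First, we give $C_1$ and $C_2$ encoders of a special form. The parity checks of an invariant code form a constant-sized matrix whose entries are linear combinations of right translations. We rescale the local codes so that, when every translation is replaced by $1$, this matrix has full row rank. The checks can then be solved by a geometric series. For our groups the series terminates after $O(\log^2|H|)$ terms, as the augmentation ideal of the group algebra is nilpotent of that index. Hence encoding takes $O(\log^2|H|)$ steps, each a short linear combination of right translates.

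Second, we run this encoder under the protection of the code that we are leaving. The permutation $h\mapsto h^{-1}$ turns a left-invariant code into a right-invariant one. If we apply the encoder to \emph{all} components of a word in a right-invariant code, then every intermediate value is again a word of that code, and can be repaired. At the end we keep the encoding of the one component that we want.

This switching gadget gives multiplication in time $O(\log^2\bar N)$. Multiplying by fixed codewords lets us mask arbitrary sets of logical dits. Masks and left translations then implement any permutation through a Bene\v{s} network with $O(\log\bar N)$ layers, which accounts for the third logarithm. Finally, the same gadget moves data to and from a code of rate close to $1$, in which almost all of the data is kept.

\subsection{Comparison to Prior Fault-Tolerance Schemes}\label{sec:priorft}
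Schemes based on repetition \cite{vN56,Pip85} lose a logical bit as soon as the adversary can afford all of its copies. Spielman \cite{Spi96} computed on Reed--Solomon codes, which also tolerates only a polynomially small fraction of adversarial errors. G\'al and Szegedy \cite{GS95} obtained stronger protection from PCPs, with an input encoding that depends on the circuit.

The closest work in our model is \cite{ABGNV26}, whose plan of transversal products, code switching, and routing we follow. Its codes are tensor products with a growing number of factors, each of which costs some distance. The table compares the results for fixed $\epsilon$, with $\Lambda=2^{O((\log\bar N)^{2/3})}$.

\begin{center}
\begin{tabular}{lccc}
Scheme & Space & Time overhead & Error rate\\\hline
\cite{ABGNV26}, correction & $\Lambda\bar N$ & $\Lambda$ & $1/\Lambda$\\
\cite{ABGNV26}, detection only & $\bar N^{1+\epsilon}$ & $\operatorname{polylog}\bar N$ & $1/\operatorname{polylog}\bar N$\\
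\cite{GJ26}, quantum, noiseless classical control & $(1+\epsilon)\bar N$ & $O(\bar N)$ & $\Omega(1)$\\
Theorem~\ref{thm:inf} & $(1+\epsilon)\bar N$ & $O(\log^3\bar N)$ & $\Omega(1)$
\end{tabular}
\end{center}

In the quantum setting, Breuckmann, Golowich, and Vazirani \cite{BGV26} tolerate $N^{1-o(1)}$ errors per timestep. Gay and Jeronimo \cite{GJ26} recently reached error rate $\epsilon^{O(1)}$ in space $(1+\epsilon)\bar N$. Their scheme performs Toffoli gates one at a time, and leaves decoding to a free, noiseless classical computer. It therefore does not give a scheme in the present model, and our theorem does not imply theirs. We borrow from them, and from Gottesman \cite{Got14}, the division into a high-rate memory and a small processor.

The work \cite{ABGNV26} also derives PCPs from its detection scheme. That application requires testing arbitrarily corrupted inputs, which we do not address.

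\subsection{Comparison to Prior Code Constructions}\label{sec:priorcodes}
Dinur, Liu, and Zhang \cite{DLZ25} obtained low-density codes with a multiplication property by placing Reed--Solomon codes on the coset complexes of Kaufman and Oppenheim \cite{KO18}. Golowich, Tamo, and Zhu \cite{GTZ26} achieved constant check weight with dimension and distance $n^{1-\epsilon}$. Li \cite{Li26} recently constructed asymptotically good multiplicative locally testable codes, and reports an independent construction by Gay and Jeronimo.

Our codes $C_1,C_2,C_3$ are a variant of Li's, and two ideas come directly from \cite{Li26}. Each factor is constant along the lines on which the other factor is constrained, and constant rate is obtained by planting lifted Reed--Solomon codes \cite{GKS13} on blocks of bounded size. As we do not need testability, we can use the Kaufman--Oppenheim group of $4\times4$ matrices in place of Li's matrix algebras. Commuting left and right actions are familiar from the locally testable codes of \cite{DELLM22,PK22}. Our contribution is the fast encoders, the switching gadget that runs them fault-tolerantly, and the resulting scheme. We prove every property of the codes that we use.

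\section{Preliminaries}
In this section we fix parameters and definitions, and reduce fault-tolerance to a statement about noiseless programs.

\subsection{Notation}\label{sec:notation}
Fix $r=p^{e}$ with $p$ prime, and fix $0<\epsilon\le1/2$. Constants in $O(\cdot)$ may depend on $r$. A quantity is \emph{bounded} if it is at most $\epsilon^{-O(1)}$, and $O_*(\cdot)$ hides bounded factors. We write $|f|$ for Hamming weight and $f*f'$ for the pointwise product.

Let $c$ be the least integer with $c\ge2p^{12}$ and $p^{-3c}\le\epsilon/12$. Set
\[
\delta=p^{-3c},\qquad \mu=\tfrac14(\delta/2)^8 .
\]
Let $q=p^\ell$ be the least power of $p$ with $q\ge2^{11}(2/\delta)^8$. Let $\F$ be the field of order $q^{49e}$. It contains $\F_q$ and $\F_r$, and we put $\kappa=[\F:\F_r]$. All of $1/\delta$, $1/\mu$, $q$, $|\F|$ are bounded. We call elements of $\F$ \emph{symbols}, and store each as $\kappa$ dits in a fixed basis $\beta_1,\dots,\beta_\kappa$. Codes are $\F$-linear unless stated otherwise.

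\subsection{Error-Correcting Codes}
Let $\RS$ be the code of functions $\F_q\to\F$ given by polynomials of degree less than $(1-\delta)q$. It has rate $1-\delta$ and is translation invariant. The Welch--Berlekamp algorithm gives a circuit of bounded size that corrects any pattern of fewer than $\delta q/2$ errors.

Let $\Lift$ be the code of functions $f:\F_q^4\to\F$ such that $\tau\mapsto f(u+\tau v)$ lies in $\RS$ for all $u,v\in\F_q^4$. It is invariant under invertible affine maps. We include the short proof of its rate.

\begin{lemma}[\cite{GKS13}]\label{lem:lift}
The rate of $\Lift$ is at least $2/3$.
\end{lemma}
\begin{proof}
The monomials $X_1^{a_1}\cdots X_4^{a_4}$ with $0\le a_i<q$ form a basis of all functions. Split the top $3c$ of the $\ell$ base-$p$ digit positions into $c$ windows of three consecutive positions. For all but a $(1-p^{-12})^c\le1/3$ fraction of the monomials, there is a window $\{k,k+1,k+2\}$ on which all four exponents have zero digits. We show that such monomials lie in $\Lift$.

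By Lucas' theorem, the restriction to a line is a combination of powers $\tau^{j_1+\dots+j_4}$, where each $j_i<q$ also has zero digits on the window. Write
\[
j_1+\dots+j_4=j'+p^{k+3}j''+qj''',\qquad j'\le4(p^k-1),\quad j''<p^{\ell-k-3},\quad j'''\le3 .
\]
Since $\tau^q=\tau$ on $\F_q$, we may replace this exponent by $j'+j'''+p^{k+3}j''$. This number is less than $4p^k+q-p^{k+3}\le q-p^k\le(1-\delta)q$.
\end{proof}

We also use the following case of the matroid union theorem.

\begin{fact}[\cite{EF65}]\label{fact:union}
Let $P_1,\dots,P_d$ be matrices over a field, with columns indexed by the same set $\Omega$. Let $\rk_j(S)$ be the rank of the columns $S$ of $P_j$. Suppose that
$\sum_j\bigl(\rk_j(\Omega)-\rk_j(S)\bigr)\le|\Omega\setminus S|$ for every $S\subseteq\Omega$. Then there are disjoint sets $J_1,\dots,J_d\subseteq\Omega$ such that the columns $J_j$ form a basis of the column space of $P_j$.
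\end{fact}

\subsection{Gates, Circuits, and Fault-Tolerance}
In each timestep, a circuit applies gates to disjoint sets of dits. A gate may initialize a new dit to $0$, terminate a dit, or perform one of the updates
\[
x_1\leftarrow x_1+a,\qquad x_2\leftarrow x_2+ax_1,\qquad x_3\leftarrow x_3+ax_1x_2\qquad(a\in\F_r).
\]
The \emph{space} of a circuit is the total number of dits, active or not, and its \emph{time} is the number of timesteps. We regard inactive logical dits as holding $0$. Thus the inputs and outputs of a logical circuit with space $\bar N$ are vectors in $\F_r^{\bar N}$.

\begin{definition}[\cite{ABGNV26}]\label{def:ft}
Let $\Enc$ be an injective $\F_r$-linear map on $\F_r^{\bar N}$. A circuit $\cR$ is a \emph{fault-tolerant gadget} for $\bar\cR$, with thresholds $\lin,\lrun,\lout$, if the following hold for every input $x$ of $\bar\cR$.
\begin{enumerate}
\item Without faults, $\cR$ maps $\Enc(x)$ to $\Enc(\bar\cR(x))$.
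\item If fewer than $\lin$ dits of $\Enc(x)$ are changed, and fewer than $\lrun$ dits are changed after each timestep, then the output differs from $\Enc(\bar\cR(x))$ in fewer than $\lout$ dits.
\end{enumerate}
\end{definition}

\subsection{Gadget Composition}
We describe gadgets as programs on \emph{registers}, each holding a word in $\F^n$.

\begin{definition}
A map from a tuple of registers to one register is \emph{$w$-local} if each output symbol is computed by its own arithmetic circuit over $\F_r$ of size at most $w$, counting input and output dits, and each input symbol is read by at most $w$ of these circuits. It is \emph{local} if $w$ is bounded.

A code $C\subseteq\F^n$ is \emph{reducible} if it has a \emph{reducer}, meaning a local map $\Red$ with
\[
|\Red(f+z)-f|\le|z|/2\qquad\text{for all }f\in C\text{ and }|z|\le\mu n .
\]
\end{definition}

Taking $z=0$ shows that $\Red$ fixes codewords. Hence a reducible code has distance greater than $\mu n$. Reducibility is preserved by permuting coordinates, and by applying an automorphism of $\F$ to all symbols.

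\begin{definition}
A \emph{program} is a sequence of steps. Each step writes the value of a local map into a new or existing register, and may then discard registers. The program is \emph{protected}, for a given set of legal inputs, if initially and after every step each register lies in a reducible code. This code may depend on the register and the step, but not on the input.
\end{definition}

Writing a fixed word into a register counts as a local map. Protected programs can be run one after another, with other protected registers standing idle. The next lemma is the only place where faults appear.

\begin{lemma}\label{lem:compile}
Consider a protected program with $L\ge1$ steps that starts and ends with the same $M\ge1$ registers, and holds at most $w$ other registers at a time. Suppose that all of its steps and reducers are $w$-local. Then there is a circuit with space $M\kappa n+O(w^2n)$ and time $LMw^{O(1)}$ that agrees with the program on legal inputs. It satisfies the error guarantee of Definition~\ref{def:ft} with
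\[
\lin=\lout=\frac{\mu n}{4w}\ \ge\ \lrun=\Omega\Bigl(\frac{\mu n}{Mw^5}\Bigr).
\]
\end{lemma}
\begin{proof}
We implement a $w$-local map in time $O(w)$ with $O(wn)$ scratch dits. Each output symbol receives private copies of its inputs, in $w$ rounds given by an edge coloring. It evaluates its circuit in private scratch space. We then reset the target register, copy the results into it, and terminate the scratch dits. A gate never changes its controls. Therefore a fault on a scratch dit spoils at most one output symbol, and a fault on a register dit spoils at most its own symbol and $w$ output symbols.

A \emph{sweep} applies the appropriate reducer to each register in turn, reusing the scratch space. Our circuit follows each step of the program with $\lceil\log_2(16w^2)\rceil$ sweeps. As $\kappa\le w$, it has the stated space and time. It is correct without faults because reducers fix codewords.

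Let $D=O(Mw^2)$ bound the time of one step or one sweep. Put $\Delta=\mu n$, and choose $\lrun$ so that
\[
\phi:=(w+1)D\lrun=\Delta/(32w^2).
\]
Let $\eta$ be the total number of symbols, over all registers, that differ from the noiseless run. A step changes $\eta$ to at most $(w+1)\eta+\phi$. If $\eta+\phi\le\Delta$, then during a sweep each register has at most $\Delta$ errors when its turn comes, so the sweep changes $\eta$ to at most $\eta/2+\phi$.

Suppose that $\eta\le\Delta/(4w)$ before a step, as is true at the input. After the step, $\eta\le\Delta/2+\phi$. Every sweep preserves this bound, so the condition $\eta+\phi\le\Delta$ always holds. After the last sweep,
\[
\eta\le\frac{\Delta}{16w^2}+2\phi=\frac{\Delta}{8w^2}.
\]
This restores the hypothesis for the next step. At the output it leaves at most $\kappa\Delta/(8w^2)<\lout$ wrong dits.
\end{proof}

\section{Code Family}
In this section we construct the codes and their encoders. All implicit bounds are uniform in the size parameter $m$ introduced below.

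\subsection{The Group}\label{sec:group}
Let $m\ge4$. We work with $4\times4$ matrices over $\F_q[t]/(t^m)$, with indices taken modulo $4$. Let $\mathbf e_{i,j}$ denote the matrix units, and put $e_{i,j}(a)=I+a\mathbf e_{i,j}$. Following \cite{KO18}, define
\[
U_i=\{e_{i,i+1}(\alpha t):\alpha\in\F_q\}\cong\F_q,\qquad G=G_m=\langle U_1,U_2,U_3,U_4\rangle .
\]
We call the cosets $gU_i$ \emph{$i$-lines}. From now on, registers are indexed by $G$, so $n=|G|$. Let $\bar G=G_4$, and let $H$ be the kernel of the reduction map $G\to\bar G$.

\begin{lemma}\label{lem:size}
$G_m$ is a $p$-group with $|G_m|\ge q^{\lfloor m/4\rfloor}$. Moreover $|G_{m+1}|\le q^{16}|G_m|$ and $|\bar G|\le q^{48}$.
\end{lemma}
\begin{proof}
The matrices congruent to $I$ modulo $t$ form a group of order $q^{16(m-1)}$ that contains $G_m$. The kernel of $G_{m+1}\to G_m$ has order at most $q^{16}$. For the lower bound, recall that $[e_{i,j}(a),e_{j,k}(b)]=e_{i,k}(ab)$ for distinct $i,j,k$. Thus $e_{4,2}(t^2)\in G$. Successive commutators with $e_{2,3}(t)$, $e_{3,4}(t)$, $e_{4,2}(t^2)$ turn $e_{1,2}(a)$ into $e_{1,2}(at^4)$. So $G$ contains $e_{1,2}(a)$ for every $a$ in the $\F_q$-span of $t,t^5,t^9,\dots$.
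\end{proof}

The subgroups $U_{i-1}$ and $U_{i+1}$ commute. Let $K_i=U_{i-1}U_{i+1}$, so that $K_1=K_3$ and $K_2=K_4$. Let $A_i$ consist of the matrices
\[
I+\alpha_1t\,\mathbf e_{i,i+1}+\alpha_2t^2\mathbf e_{i-1,i+1}+\alpha_3t^2\mathbf e_{i,i+2}+\alpha_4t^3\mathbf e_{i-1,i+2},\qquad\alpha\in\F_q^4 .
\]
By the commutator identity, $A_i$ is a subgroup of $G$. It is isomorphic to the additive group $\F_q^4$, with $U_i$ as its first axis. Conjugation by $e_{i-1,i}(\beta t)$ and by $e_{i+1,i+2}(\beta t)$ sends $\alpha$ to
\begin{equation}\label{eq:conj}
(\alpha_1,\ \alpha_2+\beta\alpha_1,\ \alpha_3,\ \alpha_4+\beta\alpha_3)\qquad\text{and}\qquad(\alpha_1,\ \alpha_2,\ \alpha_3-\beta\alpha_1,\ \alpha_4-\beta\alpha_2)
\end{equation}
respectively. So $K_i$ normalizes $A_i$ and acts on it linearly. Also $A_i\cap K_i=1$. The entries of matrices in $A_iK_i$ have degree at most $3$ in $t$, so $A_iK_i\cap H=1$.

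Fix a set $B\subseteq G$ of coset representatives for $H$, with $1\in B$. Its size is bounded. The \emph{components} of $f\in\F^G$ are the functions $f_b\in\F^H$ given by $f_b(h)=f(hb)$ for $b\in B$. In particular $f|_H$ is a component. For $s\in H$ and $x\in\F^H$, define
\[
(\sL_sx)(h)=x(sh),\qquad(\sR_sx)(h)=x(hs),\qquad(\iota x)(h)=x(h^{-1}).
\]
These operators act on $\F^G$ componentwise. Then $(\sL_sf)(g)=f(sg)$, and
\begin{equation}\label{eq:lr}
\sL_s\sR_{s'}=\sR_{s'}\sL_s,\qquad \sR_s\,\iota=\iota\,\sL_{s^{-1}} .
\end{equation}
A code $C\subseteq\F^G$ is \emph{invariant} if $\sL_sC=C$ for every $s\in H$.

The next bound is in the spirit of Jennings' theorem \cite{Jen41}, and has a direct proof.

\begin{lemma}\label{lem:nil}
There is $\nu=O_*(m^2)$ such that $(\sR_{s_1}-1)\cdots(\sR_{s_\nu}-1)=0$ on $\F^H$ for all $s_1,\dots,s_\nu\in H$.
\end{lemma}
\begin{proof}
Write $h=I+\sum_{k=1}^{m-1}t^kX_k$. Regard the $16\ell$ coordinates of $X_k$ over $\F_p$ as variables of weight $k$. Every function $H\to\F$ is given by a polynomial of degree less than $p$ in each variable. Its weighted degree is less than $\nu:=8p\ell m^2$.

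Since $s\equiv I\pmod t$, the substitution $h\mapsto hs$ adds to each variable an affine function of variables of smaller weight. Hence $\sR_s-1$ kills constants, and strictly lowers the weighted degree of every other polynomial.
\end{proof}

\subsection{Error Reduction}
Give $\mathbb R^G$ the inner product of the uniform measure, and let $\Pi_i$ be the orthogonal projection that averages over each $i$-line. The following estimate is a form of the angle criterion of \cite{DJ02,EJ10}. We prove it by the squaring argument used in \cite{FNW92}.

\begin{lemma}\label{lem:expand}
If $z\in\mathbb R^G$ has mean zero, then $\|\Pi_4\Pi_3\Pi_2\Pi_1z\|^2\le(288/q)\|z\|^2$.
\end{lemma}
\begin{proof}
Let $\gamma=q^{-1/2}\le1/6$, and let $\Pi_{ij}$ average over the cosets $g\langle U_i,U_j\rangle$. We first show that
\begin{equation}\label{eq:angle}
\|\Pi_i\Pi_j-\Pi_{ij}\|\le\gamma\qquad(i\ne j).
\end{equation}
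If $j=i+2$ the difference is zero. Taking adjoints if necessary, we may otherwise assume $j=i+1$. By \eqref{eq:conj}, $\langle U_i,U_j\rangle=V\rtimes U_j$, where $V\cong\F_q^2$ is the plane $\alpha_2=\alpha_4=0$ in $A_i$. On each coset of this group, right-$U_j$-invariant functions are functions on $V$. The operator $\Pi_j\Pi_i\Pi_j$ averages them over the shifts $\alpha(1,-\beta)$ with $\alpha,\beta\in\F_q$ uniform. A nontrivial character of $V$ is trivial on at most one of these $q$ directions, so its eigenvalue is at most $1/q$. Thus $\|\Pi_j\Pi_i\Pi_j-\Pi_{ij}\|\le1/q$, which gives \eqref{eq:angle}.

Put $Q_i=I-\Pi_i$. Any two orthogonal projections satisfy $\|\Pi+\Pi'\|\le1+\|\Pi\Pi'\|$. So $Q_i+Q_j$ vanishes on the image of $\Pi_{ij}$, and is at least $1-\gamma$ on its orthogonal complement. Therefore $(Q_i+Q_j)^2\succeq(1-\gamma)(Q_i+Q_j)$, that is,
\[
Q_iQ_j+Q_jQ_i\succeq-\gamma(Q_i+Q_j).
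\]
Summing over pairs, $S=\sum_iQ_i$ satisfies $S^2\succeq(1-3\gamma)S$. The kernel of $S$ consists of the constants, so $S\succeq1/2$ on functions of mean zero.

Now let $v=\Pi_4\Pi_3\Pi_2\Pi_1z$. By \eqref{eq:angle}, every commutator of two projections $\Pi_i,\Pi_j$ has norm at most $2\gamma$. Moving $Q_i$ past at most three projections until it meets $\Pi_i$ gives $\|Q_iv\|\le6\gamma\|z\|$. Hence $\frac12\|v\|^2\le\sum_i\|Q_iv\|^2\le144\gamma^2\|z\|^2$.
\end{proof}

A \emph{line code} is specified by choosing a local code for each line of each of the four types. The local code is either the repetition code, or $\RS$ with its coordinates multiplied by nonzero scalars. The line code consists of all $f\in\F^G$ that restrict to the chosen code on every line. We decode it in the manner of \cite{SS96,Zem01}.

\begin{lemma}\label{lem:reduce}
Every line code is reducible.
\end{lemma}
\begin{proof}
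For $i=1,\dots,4$ in turn, decode all $i$-lines. This map is local, since each output depends on at most $q^4$ inputs and each input affects at most $q^4$ outputs.

Let $z_0$ be the indicator of the initial errors, with mean $\eta\le\mu$, and let $z_i$ be the indicator after round $i$. A line with fewer than $\delta q/2$ errors is corrected, so $z_i\le(2/\delta)\Pi_iz_{i-1}$ pointwise. By Lemma~\ref{lem:expand}, the final error density is
\[
\|z_4\|^2\le(2/\delta)^8\|\Pi_4\Pi_3\Pi_2\Pi_1z_0\|^2\le(2/\delta)^8\Bigl(\eta^2+\frac{288\eta}{q}\Bigr)\le\Bigl(\frac14+\frac{288}{2048}\Bigr)\eta\le\frac\eta2.\qedhere
\]
\end{proof}

\subsection{Fast Encoders}

\begin{definition}
A linear map $E:\F^H\to\F^G$ is \emph{fast} if the components of $E(x)$ can be computed from $x$ by $O_*(m^2)$ instructions on a bounded number of variables in $\F^H$. Each instruction sets a variable to a linear combination of boundedly many right translates $\sR_sy$ of variables $y$.
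\end{definition}

By \eqref{eq:lr}, fast maps commute with every $\sL_s$. The next lemma says that whenever constraint counting promises positive rate, the constraints can be rescaled to admit fast systematic encoders.

\begin{lemma}\label{lem:encode}
Let $K,V_1,\dots,V_d\le G$ with $1\le d\le4$, where $K$ normalizes each $V_j$, and $V_j\cap K=V_jK\cap H=1$. Let $\cL_j\subseteq\F^{V_j}$ be a code that is invariant under the coordinate permutations $v\mapsto v_0uvu^{-1}$ for $v_0\in V_j$ and $u\in K$. Suppose that
\[
\sigma:=\sum_j\bigl(1-\dim\cL_j/|V_j|\bigr)<1 .
\]
Then there are functions $\theta_j:G\to\F^\times$ constant on double cosets $HgK$, a set $B_0\subseteq B$ with $1\in B_0$ and $|B_0|=(1-\sigma)|B|/|K|$, and fast maps $E^b$ for $b\in B_0$, such that every $f=E^b(x)$ satisfies:
\begin{enumerate}
\item $f(gu)=f(g)$ for all $g\in G$ and $u\in K$.
\item The function $v\mapsto(\theta_j*f)(gv)$ lies in $\cL_j$ for all $g\in G$ and all $j$.
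\item $f_b=x$, and $f_{b'}=0$ for all $b'\in B_0\setminus\{b\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose representatives $\Omega\subseteq B$ for the double cosets $HgK$, with $1\in\Omega$. We identify $\Omega$ with $\bar G/K$. As $H$ is normal and $H\cap K=1$, each element of $G$ is uniquely $h\omega u$ with $h\in H$, $\omega\in\Omega$, $u\in K$. So a function satisfying item~1 is freely specified by $(f_\omega)_{\omega\in\Omega}$, and each of its components is a right translate of some $f_\omega$.

\emph{The checks.} Consider item~2 with $\theta_j=1$. By the invariance of $\cL_j$, it suffices to impose it at one point of each left coset of $V_jK$. We use the points $hg$, where $h\in H$ and $g$ ranges over representatives of the double cosets $HgV_jK$. For such a $g$, write $gv=s_v\omega_vu_v$ for $v\in V_j$. The conditions become
\[
\sum_{v\in V_j}\psi(v)\,\sR_{s_v}f_{\omega_v}=0,
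\]
with $\psi$ ranging over a basis of $\cL_j^\perp$. Let $P_j$ be the matrix of these equations, with columns indexed by $\Omega$. Let $\bar P_j$ be the matrix over $\F$ obtained by replacing every $\sR_s$ with $1$.

As $g$ and $v$ vary, $\omega_v$ takes each value in $\Omega$ exactly once. Hence $\bar P_j$ has independent rows, and their number is $\sigma_j|\Omega|$, where $\sigma_j=1-\dim\cL_j/|V_j|$. The kernel of $\bar P_j$ consists of the functions on $\bar G/K$ for which $v\mapsto f(\bar gv)$ lies in $\cL_j$ for every $\bar g\in\bar G$. So the transitive action of $\bar G$ on $\Omega$ preserves the row space of $\bar P_j$, and therefore maps column bases to column bases.

\emph{Rescaling.} Let $S\subseteq\Omega$. A uniformly random translate of a column basis of $\bar P_j$ has $\sigma_j|\Omega\setminus S|$ elements outside $S$ on average. Thus $\rk_j(\Omega)-\rk_j(S)\le\sigma_j|\Omega\setminus S|$. By Fact~\ref{fact:union}, there are disjoint column bases $J_1,\dots,J_d$. Their union $J$ has size $\sigma|\Omega|<|\Omega|$. After translating them all by one element of $\bar G$, we may assume $1\notin J$. Put $B_0=\Omega\setminus J$.

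For $\zeta\in\F^\times$, let $\theta_j$ equal $\zeta$ on the double cosets in $J_j$, and $1$ elsewhere. Item~2 now reads $P(f_\omega)_{\omega\in\Omega}=0$, where $P$ stacks the matrices $P_j$ after multiplying the columns $J_j$ of $P_j$ by $\zeta$. Define $\bar P$ in the same way, and use subscripts to select columns. The determinant of the square matrix $\bar P_J$ is a polynomial in $\zeta$, and its coefficient of $\zeta^{|J|}$ is $\pm\prod_j\det(\bar P_j)_{J_j}\ne0$. Since $|J|\le q^{48}<|\F^\times|$, we can fix $\zeta$ so that $\bar P_J$ is invertible.

\emph{Solving the checks.} Prescribe the components in $B_0$ by item~3. The remaining components $z=(f_\omega)_{\omega\in J}$ must satisfy $P_Jz=-P_bx$, or equivalently
\[
z=Qz+y,\qquad\text{where}\quad Q=I-\bar P_J^{-1}P_J,\quad y=-\bar P_J^{-1}P_bx .
\]
Each entry of $Q$ is a combination of boundedly many right translations whose coefficients sum to zero. It is therefore a combination of operators $\sR_s-1$, and Lemma~\ref{lem:nil} gives $Q^\nu=0$. Starting from $z=0$, we reach the solution after $\nu$ iterations of $z\leftarrow Qz+y$. This computation, followed by one translation for each component of $f$, shows that $E^b$ is fast.
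\end{proof}

\subsection{Codes for Storage and Multiplication}

\begin{lemma}\label{lem:codes}
There are invariant reducible codes $C_0,C_1,C_2,C_3\subseteq\F^G$ with the following properties.
\begin{enumerate}
\item There are a set $B_0\subseteq B$ of size $(1-4\delta)|B|$ and fast maps $E_0^b:\F^H\to C_0$ for $b\in B_0$, such that $E_0^b(x)_b=x$ and $E_0^b(x)_{b'}=0$ for $b'\in B_0\setminus\{b\}$.
\item For $i=1,2$ there is a fast map $E_i:\F^H\to C_i$ with $E_i(x)|_H=x$.
\item $f*f'\in C_3$ for all $f\in C_1$ and $f'\in C_2$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $C_0$, apply Lemma~\ref{lem:encode} with $K=1$, the subgroups $U_1,\dots,U_4$, and the local code $\RS$. Here $\sigma=4\delta$. Let $C_0$ be the line code defined by item~2 of that lemma.

Next apply Lemma~\ref{lem:encode} with $K=K_1=K_3$, the subgroups $A_1,A_3$, and the local code $\Lift$. Its hypotheses hold by Section~\ref{sec:group}, and $\sigma\le2/3$ by Lemma~\ref{lem:lift}. Call the resulting scalings $\theta_1,\theta_3$, and let $E_1$ be the resulting encoder for $b=1$. In the same way, $K=K_2=K_4$ and $A_2,A_4$ give $\theta_2,\theta_4$ and $E_2$. Say that $f$ \emph{passes test $i$} if $\theta_i*f$ restricts to a word of $\RS$ on every $i$-line. Define
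\begin{align*}
C_1&=\{f:\ f\text{ passes tests }1,3\text{ and is constant on each $2$-line and each $4$-line}\},\\
C_2&=\{f:\ f\text{ passes tests }2,4\text{ and is constant on each $1$-line and each $3$-line}\},\\
C_3&=\{f:\ f\text{ passes all four tests}\}.
\end{align*}
Since $U_i$ is a line in $A_i$, the images of $E_1,E_2$ lie in $C_1,C_2$. On any $i$-line, one of $f\in C_1$ and $f'\in C_2$ is constant and the other passes test $i$. This proves item~3.

All four codes are line codes, hence reducible by Lemma~\ref{lem:reduce}. They are invariant because left multiplication by $H$ permutes the lines of each type and preserves the scalings.
\end{proof}

\section{Fault-Tolerant Gadgets}\label{sec:gadgets}
In this section we give protected programs for the operations needed to simulate a circuit. Each uses a bounded number of registers, and leaves its inputs in place unless stated otherwise.

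\subsection{Code Switching Gadget}

\begin{lemma}\label{lem:switch}
Let $C$ be an invariant reducible code, let $b\in B$, and let $E$ be a fast map whose image lies in a reducible code. Then a protected program with $O_*(m^2)$ steps computes $E(f_b)$ from $f\in C$.
\end{lemma}
\begin{proof}
We first compute $E(\iota f_b)$. Write $\iota f$ into a new register. It lies in the code $\iota C$, which is reducible because $\iota$ permutes coordinates. By \eqref{eq:lr}, $\iota C$ is closed under every $\sR_s$.

Now run the instructions for $E$ with a whole register in place of each variable, and with $\iota f$ as the input. Translations act on all components at once. Every instruction is a local map, and its result is a linear combination of right translates of words in $\iota C$. So every register stays in $\iota C$.

Instructions do not mix components. Hence component $b$ of each register equals the value of the corresponding variable when $E$ is run on $\iota f_b$. One more local step assembles $E(\iota f_b)$ from component $b$ of the $|B|$ output registers. This word lies in a reducible code by assumption, and we discard the intermediate registers.

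To remove the inversion, use this procedure twice. The first use, with encoder $E_1$, produces a word of $C_1$ whose restriction to $H$ is $\iota f_b$. The second use, with code $C_1$ and encoder $E$, produces $E(\iota\iota f_b)=E(f_b)$.
\end{proof}

\subsection{Arithmetic Gadgets}
We compute on messages encoded by $E_1$. Three operations take a single protected step: preparing $E_1(x)$ for a fixed $x$, taking a linear combination of two encodings, and applying a left translation. For the last, recall that $\sL_sE_1(x)=E_1(\sL_sx)$.

\begin{lemma}\label{lem:mult}
A protected program with $O_*(m^2)$ steps computes $E_1(x*y)$ from $E_1(x)$ and $E_1(y)$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:switch} to obtain $E_2(y)$. In one step, compute $E_1(x)*E_2(y)$. By Lemma~\ref{lem:codes}, this word lies in $C_3$ and restricts to $x*y$ on $H$. Apply Lemma~\ref{lem:switch} again, with code $C_3$ and encoder $E_1$.
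\end{proof}

\subsection{Permutation Gadget}
We use the standard fact behind Bene\v{s} networks \cite{Ben64}. Every permutation of a finite grid $X\times Y$ factors as $\pi_1\pi_2\pi_3$, where $\pi_1,\pi_3$ change only the $X$-coordinate and $\pi_2$ changes only the $Y$-coordinate. The factors can be found in polynomial time, by edge-coloring an $|X|$-regular bipartite multigraph on two copies of $Y$.

\begin{lemma}\label{lem:perm}
For every permutation $\pi$ of the set $H$, a protected program with $O_*(m^3)$ steps computes $E_1(x\circ\pi)$ from $E_1(x)$.
\end{lemma}
\begin{proof}
As $H$ is a $p$-group, it has normal subgroups $H=H_0>H_1>\dots>H_d=1$ with successive indices $p$. Here $d=O_*(m)$. Pick $s_i\in H_{i-1}\setminus H_i$. Call a permutation \emph{$i$-simple} if it sends each $h$ to $s_i^ah$ for some integer $a=a(h)$ with $|a|<p$.

Identify a coset $H_{i-1}g$ with the grid $\{0,\dots,p-1\}\times H_ig$ through $(a,h)\mapsto s_i^ah$. Fixing $a$ gives a coset of $H_i$. By the fact above, a permutation that preserves every coset of $H_{i-1}$ equals $\pi_1\pi_2\pi_3$, where $\pi_1,\pi_3$ are $i$-simple and $\pi_2$ preserves every coset of $H_i$. By induction, $\pi$ is a product of $2d$ simple permutations.

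If $\pi'$ is $i$-simple, let $\chi_a\in\F^H$ be the indicator of $\{h:a(h)=a\}$. Then
\[
x\circ\pi'=\sum_{|a|<p}\chi_a*\sL_{s_i^a}x .
\]
We evaluate this sum with $2p-1$ uses of Lemma~\ref{lem:mult}, preparing the fixed words $E_1(\chi_a)$ as they are needed. Applying the $2d$ factors in turn proves the lemma.
\end{proof}

\subsection{Memory Gadgets}
A \emph{memory register} stores vectors $x^{b,j}\in\F_r^H$, for $b\in B_0$ and $1\le j\le\kappa$, as the word
\begin{equation}\label{eq:memory}
f=\sum_{b,j}\beta_jE_0^b(x^{b,j})\in C_0 .
\end{equation}
We call these vectors its \emph{lanes}. Since $f_b=\sum_j\beta_jx^{b,j}$, this encoding is injective. It stores $(1-4\delta)\kappa n$ logical dits in $\kappa n$ physical dits.

\begin{lemma}\label{lem:memory}
For each lane $(b,j)$, there are protected programs with $O_*(m^2)$ steps for the following tasks.
\begin{enumerate}
\item (Load) Compute $E_1(x^{b,j})$ from the memory register.
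\item (Store) Given $E_1(y)$ with $y\in\F_r^H$, add $y$ to the lane $x^{b,j}$ in place.
\end{enumerate}
\end{lemma}
\begin{proof}
Every $\F_r$-linear map $\F\to\F$ has the form $z\mapsto\sum_{i<\kappa}\alpha_iz^{r^i}$. Choose the $\alpha_i$ so that this map extracts the coefficient of $\beta_j$. For each $i$, raising all symbols of $f$ to the power $r^i$ is a local step. It produces a word in a conjugate of $C_0$, which is again an invariant reducible code. Lemma~\ref{lem:switch} then gives $E_1(f_b^{r^i})$, and
\[
\sum_i\alpha_iE_1(f_b^{r^i})=E_1(x^{b,j}).
\]
To store, use Lemma~\ref{lem:switch} to compute $E_0^b(y)$, and add $\beta_jE_0^b(y)$ to $f$.
\end{proof}

\section{Fault-Tolerance Scheme}
In this section we choose the size of the group and assemble the gadgets.

\begin{theorem}[Main result]\label{thm:main}
For every prime power $r$ there is a constant $a$ with the following property. For every $0<\epsilon\le1/2$ and every $\bar N\ge\epsilon^{-a}$, there are $\lambda>0$ and an injective $\F_r$-linear map $\Enc$ on $\F_r^{\bar N}$ whose image has distance at least $2\lambda$. With respect to $\Enc$, every circuit $\bar\cR$ over $\F_r$ with space $\bar N$ and time $\bar T\ge1$ has a fault-tolerant gadget $\cR$ with space $N$ and time $T$, where
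\[
N\le(1+\epsilon)\bar N,\qquad T\le\epsilon^{-a}\,\bar T\log^3\bar N,\qquad\lin=\lout=\lambda\ge\lrun\ge\epsilon^aN .
\]
For fixed $r$ and $\epsilon$, both $\Enc$ and $\cR$ can be constructed in time polynomial in $\bar N$ and $\bar T$.
\end{theorem}
\begin{proof}
\emph{Parameters.} The program below runs gadgets from Section~\ref{sec:gadgets} one at a time, and holds $O(1)$ intermediate results. So there is a bounded $w$ that controls the locality of all steps and reducers, as well as the number of non-memory registers. It does not depend on $m$, on $\bar\cR$, or on the number $M$ of memory registers. Fix a bounded $W$ such that the space in Lemma~\ref{lem:compile} is at most $(M-1)\kappa n+Wn$.

Let $m\ge4$ be the largest integer with $W|G_m|\le\epsilon\bar N/2$. By Lemma~\ref{lem:size}, it exists when $a$ is large enough, and it satisfies
\[
m=O(\log\bar N),\qquad n=|G_m|\ge\frac{\epsilon\bar N}{2Wq^{16}} .
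\]
Hence $M=\lceil\bar N/((1-4\delta)\kappa n)\rceil$ is bounded, and so is the total number of lanes in $M$ memory registers. Assign the logical dits to distinct positions in these lanes, and fill the unused positions with zeros. Let $\Enc$ apply \eqref{eq:memory} to each memory register. Since $C_0$ is reducible, the image has distance greater than $\mu n$. We put $\lambda=\mu n/(4w)$.

\emph{One logical timestep.} Each logical gate changes at most one dit $u$, its target. It does so by adding a quantity of the form
\[
\alpha+\alpha'x_{u'}+\alpha''x_{u'}x_{u''},
\]
where $u',u''$ are dits of the same gate, not necessarily distinct from each other or from $u$. For initialization and termination we take $u'=u''=u$ and add $-x_u$. Sort the gates into classes according to the ordered triple of lanes that contain $u,u',u''$. The number of classes is bounded. The gates act on disjoint dits, so we may process the classes one after another.

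Fix a class, and let $x,x',x''\in\F_r^H$ be the current contents of its three lanes. By disjointness, the maps $u\mapsto u'$ and $u\mapsto u''$ on the targets of the class are injective. We view them as partial maps on $H$, and extend them to permutations $\pi',\pi''$. Collect the coefficients of the gates into vectors $\boldsymbol\alpha,\boldsymbol\alpha',\boldsymbol\alpha''\in\F_r^H$ that vanish away from the targets. The effect of the class is to add to $x$ the vector
\[
y=\boldsymbol\alpha+\boldsymbol\alpha'*(x'\circ\pi')+\boldsymbol\alpha''*(x'\circ\pi')*(x''\circ\pi'').
\]
We load $x'$ and $x''$ by Lemma~\ref{lem:memory}, and permute them by Lemma~\ref{lem:perm}. We then compute $E_1(y)$ with three uses of Lemma~\ref{lem:mult}, store it, and discard all non-memory registers. This takes $O_*(m^3)$ steps.

\emph{The physical circuit.} Doing this for every class and every timestep gives a protected program with $O_*(\bar Tm^3)$ steps. It maps the encoding of each input of $\bar\cR$ to the encoding of the corresponding output. Let $\cR$ be the circuit given by Lemma~\ref{lem:compile}. Since $4\delta\le\epsilon/3$, its space is
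\[
N\le(M-1)\kappa n+Wn\le\frac{\bar N}{1-\epsilon/3}+\frac{\epsilon\bar N}2\le(1+\epsilon)\bar N .
\]
Its time is $O_*(\bar T\log^3\bar N)$. Its thresholds satisfy $\lin=\lout=\lambda\ge\lrun=\Omega(\mu n/(Mw^5))\ge\epsilon^{O(1)}N$.

Finally, $G$ has at most $\bar N$ elements, so we can enumerate it and find the subgroups $H_i$ in polynomial time. The sets $J_j$ and scalars $\zeta$ of Lemma~\ref{lem:encode} are found by a search whose size depends only on $r$ and $\epsilon$. What remains is linear algebra and bipartite edge coloring.
\end{proof}

\end{document}
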